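\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\mt}{\mathrm m_2}
\newcommand{\step}[2]{\par\smallskip\noindent\emph{Step #1: #2.} }

\title{Stable blow-up and a second critical mass\\ for the Keller--Segel system with critical exponent}
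\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dimension $d\ge3$, the Keller--Segel system with diffusion exponent $m=2-\frac2d$ has a critical mass $M_c$ above which solutions can blow up. It also has radially decreasing self-similar blow-up solutions, whose masses fill an interval $(M_c,M_2]$. We prove that there is exactly one such profile for each mass, and that the whole family, endpoint included, is asymptotically stable under perturbations without symmetry. The resulting open set of initial data contains every radially nonincreasing density of mass larger than $M_c$.

We then show that $M_2$ is a second critical mass. A uniform ball of mass $M>M_c$ produces an atom of mass $\min\{M,M_2\}$. If $M>M_2$, every nearby datum, radial or not, produces an atom of mass exactly $M_2$, and the remaining mass within distance $r$ of the atom is comparable to $|\log r|^{-2(d-2)/(d+2)}$. These results answer questions of Blanchet and Lauren\c cot. The main tools are a spectral gap valid along the whole family and a Lyapunov functional in which the collapsing mass is screened by a uniform ball.
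\end{abstract}

\tableofcontents

\section{Introduction}

We study the formation of singularities for the system
\begin{equation}\label{KS}\tag{KS}
\partial_t\rho=\Delta\rho^m-\dive(\rho\nabla u),\qquad u=\Gamma*\rho\qquad\text{in }(0,T)\times\R^d,
\end{equation}
where $d\ge3$, $m=2-\frac2d$, and $\Gamma(x)=|x|^{2-d}/((d-2)\sigma_d)$ with $\sigma_d=|\mathbb S^{d-1}|$. It describes cells attracted by a substance that they emit \cite{Patlak,KS70}, and also an overdamped self-gravitating gas \cite{SC}. For this value of $m$, the symmetry $\rho\mapsto\lambda^d\rho(\lambda^dt,\lambda x)$ preserves the mass $M=\int\rho$.

Blanchet, Carrillo and Lauren\c cot \cite{BCL} identified a critical mass $M_c$. Solutions with $M\le M_c$ are global, and Elbar, Fern\'andez-Jim\'enez and Santambrogio \cite{EFS} have proved pointwise Aronson--B\'enilan estimates throughout this range. Radial solutions with $M>M_c$ blow up in finite time \cite{BK}. Our aim is to determine what the singularity looks like, whether it is stable, and how much mass it takes.

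In dimension $2$, the known stable singularity takes exactly the critical mass $8\pi$ and is not self-similar \cite{RS,CGMN}; see \cite{BC} for the classification of radial solutions. For $d\ge3$, the formal analysis of \cite{SC} predicts an atom of mass $M_c$, and the simulations of \cite{YB} show a nearly self-similar collapse with a fixed mass in the core. On the other hand, exact self-similar solutions with a larger mass exist.

\begin{definition}[Profiles]
A \emph{profile} is a continuous function $P\ge0$ in $L^1\cap L^\infty(\R^d)$, not identically zero, such that
\[
\nabla P^m=P\Big(\nabla\Gamma*P+\frac yd\Big).
\]
In that case $(T-t)^{-1}P(x/(T-t)^{1/d})$ solves \eqref{KS}. We call a function \emph{monotone} if it is radial and radially nonincreasing.
\end{definition}

Blanchet and Lauren\c cot \cite{BL} found a finite number $M_2>M_c$, the supremum of the masses of monotone profiles, and monotone profiles of every mass in $(M_c,M_2]$; see also \cite{SV}. They asked whether the mass determines the profile, whether these solutions are stable, and what $M_2$ means for the dynamics. We answer these three questions.

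\subsection{Main results}

\begin{theorem}[Uniqueness of the profiles]\label{thm:unique}
For each $\mu\in(M_c,M_2]$ there is exactly one monotone profile $P_\mu$ of mass $\mu$, and there is none with any other mass. The central density $P_\mu(0)$ is strictly decreasing in $\mu$.
\end{theorem}

Let $\cX$ be the set of nonnegative functions in $L^1\cap L^\infty(\R^d)$, with the norm of that space.

\begin{definition}[Spherical blow-up]
We denote by $\cO$ the set of $\rho_0\in\cX$ whose solution has a finite existence time $T$ and satisfies, for some $x_*\in\R^d$ and $\mu\in(M_c,M_2]$,
\begin{equation}\label{spherical}
\sup_{y\in\R^d}\Big|(T-t)\,\rho\big(t,x_*+(T-t)^{1/d}y\big)-P_\mu(y)\Big|\longrightarrow0\qquad\text{as }t\to T.
\end{equation}
\end{definition}

\begin{theorem}[Stability of spherical blow-up]\label{thm:stable}\leavevmode
\begin{enumerate}
\item[\rm i)] The set $\cO$ is open in $\cX$, and $T$, $x_*$ and $\mu$ are continuous functions on $\cO$.
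\item[\rm ii)] If $\rho_0\in\cO$, then $\rho$ stays bounded near every point other than $x_*$. As $t\to T$, $\rho_t$ converges narrowly to a measure $\rho_T$ with $\rho_T(\{x_*\})=\mu$.
\item[\rm iii)] Every monotone $\rho_0\in\cX$ of mass $M>M_c$ belongs to $\cO$.
\end{enumerate}
\end{theorem}

Since $P_\mu\in\cO$, item i) includes the asymptotic stability of the family of profiles. The perturbations need no symmetry, support or moment condition. By item iii), near any monotone datum of supercritical mass, however large, the atom has mass strictly above $M_c$ and at most $M_2$. The next theorem shows that the value $M_2$ is taken on open sets.

\begin{theorem}[The second critical mass]\label{thm:M2}
Let $\alpha=\frac{2(d-2)}{d+2}$.
\begin{enumerate}
\item[\rm i)] Let $\rho_0\in\cO$ have $\mu=M_2$. Either the left-hand side of \eqref{spherical} is $O((T-t)^\kappa)$ for some $\kappa>0$, or the blow-up is \emph{logarithmic}. This means that, for every $L$ with $|B_L|>M_2$,
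\[
\int_{|x-x_*|<L(T-t)^{1/d}}\rho_t-M_2\asymp|\log(T-t)|^{-\alpha},\qquad
\rho_T(B_r(x_*))-M_2\asymp|\log r|^{-\alpha}
\]
as $t\to T$ and as $r\to0$, respectively.
\item[\rm ii)] The data in $\cO$ with $\mu=M_2$ and logarithmic blow-up form an open subset of $\cX$.
\item[\rm iii)] Let $\rho_0$ be a multiple of the indicator function of a ball, with mass $M>M_c$. Then $\mu=\min\{M,M_2\}$. If $M>M_2$, the blow-up is logarithmic. In particular, all data close to $\rho_0$ then produce an atom of mass exactly $M_2$.
\end{enumerate}
\end{theorem}

\begin{remark}[Other singularities]
Monotonicity cannot be replaced by radial symmetry in Theorem~\ref{thm:stable}~iii). Remark~\ref{rem:shell} gives radial profiles with disconnected support and arbitrarily large mass; the existence of such profiles was also asked in \cite{BL}. We do not classify nonmonotone profiles, and we do not know whether $\cO$ is dense among the data of supercritical mass.
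\end{remark}

\subsection{Comparison with the literature}

\paragraph{The profiles.} For $d=3$ the profile equation is that of the homologous stellar cores of Goldreich and Weber \cite{GW}, whose numerical solution gives $M_2\approx1.045\,M_c$. Coercivity of the associated linear operator, for profiles close to the Lane--Emden star, appears in the work of Had\v zi\'c, Jang and Lam \cite{HJL} on the Euler--Poisson system. We need the whole family in every dimension. For radial perturbations we combine the scaling solution used in \cite[Proposition 5.10]{EFS}, a Pohozaev function used in \cite{BL}, and the variational approach to spectral gaps of Chen and Wang \cite{CW}.

\paragraph{Stability.} For linear diffusion in dimension $3$, the radial stability of a smooth self-similar solution is proved in \cite{GS}. Here the profiles have a free boundary, and the collapsing mass is not known in advance. At the endpoint $M_2$, the force confining the profile vanishes on the free boundary, so mass can leak out. We use the standard modulation of scale and position, as in \cite{RS,CGMN}. The new ingredient is the functional \eqref{defL}, which decreases even while mass leaks out.

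\paragraph{Monotone data.} Section~\ref{sec:radial} uses two classical ideas. These are intersection comparison with solutions that have nearly the same blow-up time \cite{SGKM}, and the control of mass and second moment in blow-up limits \cite{Suzuki}. Theorem~\ref{thm:unique} then identifies the limit.

\subsection{Notations and functional settings}

We set $q=\frac d{d-2}$, so that $m=1+\frac1q\in(1,2)$ has conjugate exponent $q+1$. The pressure of a density $\rho$ is $p=(q+1)\rho^{1/q}$. Thus $\rho=g(p)$, where $g(z)=(z_+/(q+1))^q$. We write
\[
\|f\|_*^2=\int f\,\Gamma*f,\qquad \cF[\rho]=q\int\rho^m-\frac12\|\rho\|_*^2,\qquad \mt[\rho]=\int|x|^2\rho .
\]
The notation $A\asymp B$ means $C^{-1}B\le A\le CB$. Integrals involving $\rho\nabla p$ are taken over $\{\rho>0\}$. We recall the bounds $\|\rho\|_*^2\le CM^{2/d}\int\rho^m$ and $\|\nabla\Gamma*\rho\|_{L^\infty}\le CM^{1/d}\|\rho\|_{L^\infty}^{1-1/d}$. We use the following known facts.

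\begin{enumerate}
\item[(F1)] Each $\rho_0\in\cX$ has a unique weak solution on a maximal interval $[0,T)$ \cite{BRB}. On compact time intervals it is bounded and continuous in $L^1$, with $\rho^m\in L^2_tH^1_x$. It conserves mass, and it is unbounded if $T<\infty$.

\item[(F2)] Testing the equation with truncated powers of $\rho$ gives
\[
\frac d{dt}\,q\!\int\rho^m=-\int\rho|\nabla p|^2+\int\rho^{m+1},\qquad
\frac1{\|\rho_t\|_{L^\infty}}\ge\frac1{\|\rho_{t_0}\|_{L^\infty}}-(t-t_0)\quad(t\ge t_0).
\]
In particular $(T-t)\|\rho_t\|_{L^\infty}\ge1$.

\item[(F3)] A nonnegative weak solution of
\begin{equation}\label{drift}
\partial_t\rho=\Delta\rho^m-\dive(\rho b)
\end{equation}
with $\rho,|b|\le\Lambda$ in $(-1,0]\times B_1$ has a H\"older bound in $(-\frac14,0]\times B_{1/2}$ that depends only on $d$ and $\Lambda$ \cite[Theorem 4.1]{KZ}. By classical parabolic and elliptic theory, a solution of \eqref{KS} is therefore classical where it is positive, with interior bounds on all spatial derivatives.

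\item[(F4)] By (F3), a sequence of solutions with bounded masses, uniformly bounded on compact time intervals, has a subsequence converging locally uniformly to a solution. Moreover, let $\rho_0^j\to\rho_0$ in $L^1$ with a uniform $L^\infty$ bound. Then $\rho^j\to\rho$ in $L^1\cap L^\infty$ on compact subintervals of $(0,T)$. Indeed, on the time interval provided by (F2), uniqueness identifies the limit, convergence of the masses gives convergence in $L^1$, and (F3) gives convergence in $L^\infty$. One then iterates.

\item[(F5)] Monotone data give monotone solutions \cite{KY}. By (F4), it suffices to know this for continuous compactly supported data.
\end{enumerate}

\subsection{Structure of the paper}

Section~\ref{sec:profiles} contains the spectral gap and the proof of Theorem~\ref{thm:unique}. In Section~\ref{sec:static} we introduce the Lyapunov functional and prove two estimates at a fixed time. Section~\ref{sec:stability} applies them along the flow and gives items i) and ii) of Theorem~\ref{thm:stable}. Item iii) is proved in Section~\ref{sec:radial}, and Theorem~\ref{thm:M2} in Section~\ref{sec:M2}.

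\section{Spectral gap and uniqueness of the profiles}\label{sec:profiles}

For $w>0$, let $W$ be the radial solution of
\begin{equation}\label{ode}
\Delta W+g(W)=1,\qquad W(0)=w.
\end{equation}
The pressure of a monotone profile solves \eqref{ode} where it is positive. It cannot be positive everywhere, because its radial derivative is $r/d-O(r^{1-d})$. We quote the following from \cite[Section 3]{BL}, after a change of units.

There is $w_c>0$ such that $W$ has a zero if and only if $w\ge w_c$. If $r_0$ is the first zero, then $W'<0$ on $(0,r_0)$, and $W'(r_0)=0$ exactly when $w=w_c$. Thus the monotone profiles are the functions $g(W)\ind_{B_{r_0}}$ with $w\ge w_c$. As $w\to\infty$, we have $r_0\to0$ and the mass tends to $M_c$.

Let $R$ be the first positive zero of $W'$. For $w=w_c$ we have $R=r_0$. For $w>w_c$, the equation reads $\Delta W=1$ on $(r_0,R)$, so $R$ is finite. In both cases $W''(R)=1$. By the implicit function theorem, $R$ is defined and of class $C^1$ on an open interval containing $[w_c,\infty)$. On this interval we set
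\[
B=B_R,\qquad P=g(W)\ind_B,\qquad\gamma=W(R),\qquad U=\Gamma*(P-\ind_B).
\]
Note that $\gamma<0$ for $w>w_c$ and $\gamma=0$ for $w=w_c$. Integrating \eqref{ode} gives
\begin{equation}\label{basic}
\int P=|B|,\qquad U=(W-\gamma)\ind_B,\qquad\nabla W=\nabla\Gamma*P+\frac yd\quad\text{in }B.
\end{equation}
Multiplying the last identity by $Py$ and integrating over $B$, we obtain
\begin{equation}\label{virial}
(d-2)\cF[P]+\frac1d\,\mt[P]=d\,|B|\,g(\gamma)^m .
\end{equation}

For $w\ge w_c$, define $a=g'(W)\ind_B=P^{2-m}/m$ and $z=(d-2)W+rW'$. In $B_{r_0}$ we have
\begin{equation}\label{z}
az=\dive(yP),\qquad z'=r(1-P),\qquad\Delta z+az=d.
\end{equation}

\begin{proposition}[Spectral gap]\label{prop:gap}
Let $w\ge w_c$. Let $f\ne0$ vanish outside $B_{r_0}$, with $\int f^2/a<\infty$ and
\begin{equation}\label{orth}
\int f=0,\qquad\int yf=0,\qquad\int|y|^2f=0.
\end{equation}
Then $\|f\|_*^2<\int f^2/a$.
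\end{proposition}

\begin{proof}
\step1{Reduction}
The norm $\|\cdot\|_*$ is sequentially weakly continuous on $L^2(B_{r_0})$. Hence the quotient $\|f\|_*^2/\int(f^2/a)$ attains its maximum under \eqref{orth}. The two forms and the constraints split along spherical harmonics, so some maximizer is a radial function times a spherical harmonic $Y_\ell$ of degree $\ell$. By its Euler--Lagrange equation, $f/a$ is a multiple of $\Gamma*f$ plus a polynomial. Elliptic regularity then shows that $f/a$ is bounded and continuous. It suffices to consider such an $f$.

\step2{The modes $\ell\ge1$}
Write $\phi=\Gamma*f=\varphi(r)Y_\ell$. Since $\|f\|_*^2=\int f\phi=\int|\nabla\phi|^2$, the Cauchy--Schwarz inequality reduces the claim to $\int|\nabla\phi|^2>\int a\phi^2$. This means $\langle L_\ell\varphi,\varphi\rangle>0$ in $L^2(r^{d-1}dr)$, where
\[
L_\ell=-\partial_r^2-\frac{d-1}r\partial_r+\frac{\ell(\ell+d-2)}{r^2}-a .
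\]
If $Z>0$ and $L_\ell Z\ge0$ on an open interval $I$, then
\begin{equation}\label{ground}
\langle L_\ell\varphi,\varphi\rangle\ge\int_I\Big(Z^2\big|(\varphi/Z)'\big|^2+\frac{L_\ell Z}Z\varphi^2\Big)r^{d-1}dr .
\end{equation}
This is an identity for $\varphi\in C^1_c(I)$, and Fatou's lemma extends it to limits of such functions in the energy norm.

Let $V=\partial_r(\Gamma*P)+r/d$, which equals $W'$ on $(0,r_0]$. We have $V'+\frac{d-1}rV=1-P$ and $P'=aV$. Therefore $L_1V=0$ on $(0,\infty)$.

If $\ell=1$, the condition $\int yf=0$ gives $\varphi=0$ on $[r_0,\infty)$. We apply \eqref{ground} with $Z=-V$ and $I=(0,r_0)$. The right-hand side is positive unless $\varphi$ is a multiple of $W'$. But $\varphi(r_0)=\varphi'(r_0)=0$, whereas $W'(r_0)$ and $W''(r_0)$ do not both vanish. So that case does not occur.

If $\ell\ge2$, we take
\[
Z=V'-\frac Vr=\fint_{B_r}P-P(r),
\]
which is positive on $(0,\infty)$. Applying $\partial_r-\frac1r$ to $L_1V=0$ gives $L_2Z=a'V$. Here $a$ is absolutely continuous. The product $a'V$ equals $g''(W)W'^2>0$ on $(0,r_0)$, because $q>1$, and it vanishes beyond $r_0$. Since $L_\ell\ge L_2$, \eqref{ground} gives the claim.

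\step3{The radial mode}
Set $\mathfrak m(r)=\int_0^rf\,t^{d-1}dt=r^dP\xi$ and $d\nu=Pr^{d+1}dr$ on $(0,r_0)$. The constraints give $\mathfrak m(r_0)=0$ and $\int\xi\,d\nu=0$. An integration by parts using \eqref{z} yields
\begin{equation}\label{radial}
\frac1{\sigma_d}\Big(\int\frac{f^2}a-\|f\|_*^2\Big)
=\int_0^{r_0}\Big(\frac{\mathfrak m'^2}a-\mathfrak m^2\Big)r^{1-d}dr
=\int\Big(\frac Wq\xi'^2-\xi^2\Big)d\nu .
\end{equation}
The boundary term $z\mathfrak m^2/(r^dP)$ vanishes at both ends. Indeed, near $r_0$ we have $|\mathfrak m|\le C(r_0-r)a$ and $(r_0-r)^2\le CW$, so that $\mathfrak m^2/P\le CW^{q-1}$.

We introduce $\psi=-\frac{d+2}q-\frac{rW'}W$. It satisfies $\int_r^{r_0}\psi\,d\nu=r^{d+2}P/q$, and in particular $\int\psi\,d\nu=0$. We claim that
\begin{equation}\label{psi}
\psi'>r/W\qquad\text{on }(0,r_0).
\end{equation}
By \eqref{ode}, and since $PW=(q+1)P^m>2P^m$,
\[
r^{d-1}W^2\Big(\psi'-\frac rW\Big)=r^d\big(W'^2+PW-2W\big)+(d-2)r^{d-1}WW'>\Pi,
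\]
where $\Pi=r^d(W'^2+2P^m-2W)+(d-2)r^{d-1}WW'$. This Pohozaev function satisfies
\[
\Pi'=r^{d-1}W\Big(\frac{d-2}{d-1}P-(d+2)\Big),\qquad\Pi(0)=0,\qquad\Pi(r_0)\ge0.
\]
As $P$ decreases, $\Pi'$ can change sign only from positive to negative. Hence $\Pi\ge0$, which proves \eqref{psi}.

Let $|\nu|$ be the total mass of $\nu$. By the Cauchy--Schwarz inequality and Fubini's theorem,
\begin{align*}
\int\xi^2d\nu&=\frac1{|\nu|}\iint_{t<t'}(\xi(t')-\xi(t))^2\,d\nu(t)\,d\nu(t')\\
&\le\frac1{|\nu|}\iint_{t<t'}(\psi(t')-\psi(t))\Big(\int_t^{t'}\frac{\xi'^2}{\psi'}dr\Big)d\nu(t)\,d\nu(t')\\
&=\int_0^{r_0}\frac{\xi'^2}{\psi'}\Big(\int_r^{r_0}\psi\,d\nu\Big)dr=\int\frac r{q\psi'}\,\xi'^2\,d\nu .
\end{align*}
The function $\xi$ is not constant, so \eqref{psi} shows that \eqref{radial} is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $w\ge w_c$, $\vartheta=\partial_wW$ and $f=a\vartheta$. The derivative of the mass with respect to $w$ is $\int f$. Suppose that it vanishes. In $B_{r_0}$, the functions $\vartheta-\Gamma*f$ and $z-\Gamma*(az)-|y|^2/2$ are radial and harmonic, hence constant. Since $\int f=\int az=0$, it follows that $\int f^2/a=\|f\|_*^2$ and
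\[
\frac12\int|y|^2f=\int f\,\big(z-\Gamma*(az)\big)=\int az\,(\vartheta-\Gamma*f)=0 .
\]
This contradicts Proposition~\ref{prop:gap}. The mass is therefore strictly monotone on $[w_c,\infty)$. It tends to $M_c$ at infinity and its supremum is $M_2>M_c$. So it is decreasing, and it equals $M_2$ at $w_c$.
\end{proof}

From now on we use the mass $\mu$ as a $C^1$ parameter, and we write $P_\mu$, $R_\mu$, $\gamma(\mu)$. These objects are also defined for $\mu$ slightly larger than $M_2$.

\begin{lemma}\label{lem:gamma}
We have $\gamma'(M_2)>0$.
\end{lemma}

\begin{proof}
Since $\gamma<0$ for $\mu<M_2$ and $\partial_w\gamma=\vartheta(R)$, it suffices to exclude $\vartheta(R)=0$ at $w=w_c$. Suppose that this equality holds. We have $\Delta\vartheta+a\vartheta=0$ and $\Delta W+aW=1+(q-1)P$, while $z=W=W'=0$ at $R$. Green's formula with $z$ and with $W$ gives $\int_B\vartheta=\int_B\vartheta P=0$. As $P$ is strictly decreasing, $\vartheta$ changes sign at least twice in $(0,R)$.

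The restrictions of $\vartheta$ to three nodal domains span a three-dimensional space of radial functions $\phi\in H^1_0(B)$ with $\int|\nabla\phi|^2=\int a\phi^2$. Choose $\phi\ne0$ in this space so that $f=a\phi$ satisfies \eqref{orth}. Then
\[
\int\frac{f^2}a=\int f\phi\le\|f\|_*\Big(\int\frac{f^2}a\Big)^{1/2},
\]
which contradicts Proposition~\ref{prop:gap}.
\end{proof}

Thus, for $\mu>M_2$, the function $P_\mu$ has a small jump on $\partial B$. It is not a profile, but it will describe a core that is slowly losing its excess mass.

\begin{remark}[Profiles with a shell]\label{rem:shell}
Fix $\mu\in(M_c,M_2]$ and a large radius $r_1$. For $r\ge r_1$, solve the radial equation $\Delta\widetilde W+g(\widetilde W)=1$ with
\[
\widetilde W(r_1)=0,\qquad\widetilde W'(r_1)=\frac{r_1}d-\frac\mu{\sigma_dr_1^{d-1}}=:A^{(q+1)/2}.
\]
As $r_1\to\infty$, the function $x\mapsto A^{-1}\widetilde W(r_1+A^{(1-q)/2}x)$ converges locally uniformly to the solution of $h''+g(h)=0$, $h(0)=0$, $h'(0)=1$. This solution changes sign, so $\widetilde W$ has a next zero $r_2$. By the choice of slope, $P_\mu+g(\widetilde W)\ind_{\{r_1<|y|<r_2\}}$ is a profile. Its mass is at least $|B_{r_2}|$, because $\widetilde W'(r_2)\le0$.
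\end{remark}

\section{Estimates on the screened free energy}\label{sec:static}

Fix $\mu_0\in(M_c,M_2]$ and $\Lambda>0$. Let $\chi$ be a smooth monotone function, equal to $1$ on $B_K$ and to $0$ outside $B_{2K}$. We take $K\ge4R_{\mu_0}$ so large that $\chi$ can be chosen with
\begin{equation}\label{omega}
\omega:=\|\Delta\chi\|_{L^\infty}\le\frac1{8(1+|\gamma(\mu_0)|)}.
\end{equation}
Constants may depend on $d,\mu_0,\Lambda$ and $\chi$. In this section and the next, $o(1)$ denotes a quantity that tends to zero with the parameter $\delta$ below.

Let $n\in\cX$ be continuous, with pressure $p$, and suppose that $\int n\le\Lambda$ and $\|n-P_{\mu_0}\|_{L^\infty}\le\delta$. Its \emph{core mass} is
\[
N=\int\chi n=\mu_0+o(1).
\]
The symbols $P,W,U,B,R,\gamma$ now refer to the mass $N$, while $a$ and $r_0$ refer to $\mu_0$. We put
\[
f=\chi n-P,\qquad\phi=\Gamma*f,\qquad\Phi=\chi\Big(\phi-\fint_{\partial B}\phi\Big).
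\]
Then $\int f=0$ and $\|f\|_{L^\infty}+\|\phi\|_{W^{1,\infty}}=o(1)$. We call $n$ \emph{$\delta$-admissible} if, in addition, $f$ satisfies \eqref{orth}.

The \emph{screened free energy} is
\begin{equation}\label{defL}
\cL[n]=q\int n^m-\frac12\|\chi n-\ind_B\|_*^2,\qquad\text{where }|B|=N.
\end{equation}
Let $k(\mu)=\cL[P_\mu]$. By \eqref{basic} we have $\int_B\partial_\mu P=1-g(\gamma)$, and therefore
\begin{equation}\label{kprime}
k'=\int_B(W-U)\,\partial_\mu P+q\,g(\gamma)^m=\gamma-g(\gamma)^m .
\end{equation}
So $k$ decreases up to $M_2$ and, by Lemma~\ref{lem:gamma}, has a nondegenerate minimum there.

We define the excess energy, the relative entropy and the dissipation by
\begin{gather*}
\cE=\cL[n]-k(N),\qquad\cH=q\int\big(n^m-P^m-mP^{m-1}(n-P)\big),\\
\cD=\int n|\nabla\zeta|^2+\int_{B^c}n^m,\qquad\text{where }\zeta=p-U-\Phi .
\end{gather*}
We set $\cD=\infty$ if $n^m\notin H^1$. The integrand of $\cH$ is comparable to $(n-P)^2(n+P)^{m-2}$. Hence
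\begin{equation}\label{Hbasic}
\cH=o(1),\qquad\|f\|_{L^2}^2+\|n-P\|_{L^2}^2+\int_{\{P=0\}}n^m\le C\cH,\qquad\int_{B_{2K}\cap\{P=0\}}n\le C\cH^{1/m}.
\end{equation}

\begin{proposition}[Coercivity]\label{prop:coercive}
If $\delta$ is small and $n$ is $\delta$-admissible, then
\[
C^{-1}\cH-C\gamma_+^{q+1}\le\cE\le\cH+C|\gamma|\,\cH^{1/m}.
\]
\end{proposition}

\begin{proof}
Expanding the square in \eqref{defL}, and using \eqref{basic} and $\int f=0$, we find
\[
\cE=\cH-\frac12\|f\|_*^2+\int_BW_-\,n-\gamma\int_{B^c}\chi n .
\]
The sum of the last two terms is nonnegative if $\gamma\le0$. It is always $O(|\gamma|\cH^{1/m})$. By Young's inequality, it remains to show that $\frac12\|f\|_*^2\le(1-\eta)\cH$ for some fixed $\eta>0$.

There is $\eta>0$ such that every $f\in L^2(B_{2K})$ satisfying \eqref{orth} obeys
\[
\|f\|_*^2\le(1-\eta)\int\frac{f^2}{a+\eta}.
\]
Otherwise, take counterexamples for $\eta\to0$, normalized so that the integral equals $1$. A weak limit in $L^2$ vanishes outside $B_{r_0}$ and satisfies $\int f^2/a\le1\le\|f\|_*^2$, contrary to Proposition~\ref{prop:gap}. Finally, Taylor's formula gives
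\begin{equation}\label{taylor}
\cH\ge\frac m2\int\frac{(n-P)^2}{\max\{n,P\}^{2-m}}\ge\frac12\int\frac{f^2}{a+o(1)},
\end{equation}
which completes the proof.
\end{proof}

\begin{proposition}[Lower bound on the dissipation]\label{prop:diss}
If $\delta$ is small and $n$ is $\delta$-admissible, then
\[
\cH+\gamma_+^{\,q+3/2}\le C\cD .
\]
\end{proposition}

\begin{proof}
We may assume $\cD<\infty$. On $B_K$ we have $\nabla\Phi=\nabla\phi$, so
\begin{equation}\label{DU}
\int_{B_K}n|\nabla(p-U)|^2\le2\cD+C\|f\|_{L^2}^2 .
\end{equation}

\step1{A Hardy inequality across the free boundary}
We first prove
\begin{equation}\label{hardy}
\cH\le C\big(\cD+\|f\|_{L^2}^2\big).
\end{equation}
The integrand of $\cH$ is comparable to
\[
G=\frac{(n^m-P^m)^2}{n^m+P^m},
\]
which is a Lipschitz function of $(n^m,P^m)$. Let $G_1,G_2$ be its partial derivatives, and let $S=nG_1+PG_2$. With $t=n/P$, we have
\[
G_1=\frac{(t^m-1)(t^m+3)}{(t^m+1)^2},\qquad S=P\,\frac{(t^m-1)h(t)}{(t^m+1)^2},
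\]
where
\[
h(t)=t^m(t-3)+3t-1=(t-1)^3+(t^2-t^m)(3-t).
\]
Since $m<2$, the function $h$ has the sign of $t-1$: use the second expression for $t\le3$ and the first for $t>3$. Also $h'(1)=2(2-m)>0$, and $S=n$ where $P=0$. By homogeneity,
\[
nG_1^2\le C\,\frac{(n-P)^2}{n+P}\le CS .
\]

Let $\bar r=r_0/2$. We have $W'<0$ on $(0,R)$ and $W''(R)\ge\frac12$. Hence $W'\le-C^{-1}(R-r)$ on $[\bar r/2,R]$, uniformly for $N$ near $\mu_0$. In that interval, along almost every ray,
\[
(R-r)\,\partial_rG=(R-r)\big(G_1\,n\,\partial_r(p-W)+SW'\big)\le Cn|\partial_r(p-W)|^2 ,
\]
by Young's inequality. For $r_1\in(\bar r/2,\bar r)$, an integration by parts gives
\[
\int_{r_1}^RG\,dr\le(R-r_1)\,G(r_1)+C\int_{r_1}^Rn|\partial_r(p-W)|^2dr .
\]
We average over $r_1$ and over the rays. Since $G\le Cf^2$ on $B_{\bar r}$ and $G=n^m$ on $B^c$, \eqref{hardy} follows from \eqref{DU}.

\step2{The bound $\|f\|_{L^2}^2\le C\cD$}
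Suppose that this bound fails. Then there are $\delta_j$-admissible densities, with $\delta_j\to0$, such that $\cD_j/\|f_j\|_{L^2}^2\to0$. Up to a subsequence, $\hat f_j=f_j/\|f_j\|_{L^2}$ converges weakly in $L^2(B_{2K})$ to some $\hat f$ satisfying \eqref{orth}.

By \eqref{taylor} and \eqref{hardy}, $\int\hat f_j^2/(a+o(1))\le C$. Therefore $\hat f$ vanishes outside $B_{r_0}$ and $\int\hat f^2/a<\infty$. Moreover,
\begin{equation}\label{noconc}
\limsup_j\int_{\{a<\eta\}}\hat f_j^2\le C\eta\qquad\text{for every }\eta>0.
\end{equation}

On a ball compactly contained in $B_{r_0}$, set $h_j=(p_j-W_j)/\|f_j\|_{L^2}$. There we have $\hat f_j=(a+o(1))h_j$ and $\nabla(h_j-\Gamma*\hat f_j)\to0$ in $L^2$. So $h_j$ is bounded in $H^1$, and $\hat f_j$ converges strongly on this ball. Together with \eqref{noconc}, this gives $\|\hat f\|_{L^2}=1$.

In the limit, $\hat f/a-\Gamma*\hat f$ is constant on $B_{r_0}$. Multiplying by $\hat f$ and integrating contradicts Proposition~\ref{prop:gap}. Steps 1 and 2 together give $\cH\le C\cD$.

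\step3{The case $\gamma>0$}
We have $0\le U\le C(R-r)_+^2$. So $U\le\gamma/4$ on the layer $|r-R|\le\ell$, where $\ell=C^{-1}\sqrt\gamma$. On each ray, one of the following occurs.
\begin{itemize}
\item We have $p\le3\gamma/4$ on $[R-\ell,R]$. Since $W\ge\gamma$ there, $\int G\,dr\ge C^{-1}\gamma^{q+1}\ell$.
\item We have $p\ge\gamma/4$ on $[R,R+\ell]$. The same bound follows.
\item On some subinterval of the layer, $p\ge\gamma/4$ and $p$ varies by $\gamma/2$. Then $p-U$ varies by at least $\gamma/4$, and $\int n|\partial_r(p-U)|^2dr\ge C^{-1}\gamma^{q+2}/\ell$.
\end{itemize}
Each lower bound has order $\gamma^{q+3/2}$. We conclude by integrating over the rays and using \eqref{DU} and the previous steps.
\end{proof}

\section{Stability of spherical blow-up}\label{sec:stability}

Given a solution $\rho$ and $C^1$ functions $\lambda(t)>0$ and $X(t)\in\R^d$, we set
\begin{gather*}
n(s,y)=\lambda^d\rho(t,X+\lambda y),\qquad s=\int_0^t\lambda^{-d},\\
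\theta=-\frac d{dt}\lambda^d,\qquad\beta=-\lambda^{d-1}\frac{dX}{dt}.
\end{gather*}
Then $n$ solves \eqref{drift} in the variables $(s,y)$, with
\[
b=\nabla\Gamma*n+\frac\theta d\,y+\beta .
\]
A dot denotes $d/ds$.

\subsection{The differential inequality}

\begin{proposition}\label{prop:ode}
Let $\delta$ be small. On any interval where $n(s)$ is $\delta$-admissible,
\begin{gather}
|\dot N|\le C\cH^{1/m},\qquad|\theta-1|+|\beta|\le C\big(\cH^{1/m}+\gamma_+^{q+1}\big),\label{mod}\\
\dot N\le\omega\cD,\qquad\dot\cL\le-\tfrac14\cD .\label{lyap}
\end{gather}
\end{proposition}

\begin{proof}
\step1{The parameters}
Let $\mathcal R$ denote any quantity bounded by $C(1+|\theta|+|\beta|)\cH^{1/m}$. We use the identity
\[
\frac d{ds}\int\varphi n=\int n^m\Delta\varphi+\int nb\cdot\nabla\varphi
\]
with $\varphi=\chi$, $\chi y$ and $\chi|y|^2$. By \eqref{Hbasic}, the integrals over $B^c$ are of type $\mathcal R$. So is the force exerted on $B$ by the exterior mass, because H\"older's inequality gives
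\begin{equation}\label{tail}
\int_{B^c}n\,|y|^{1-d}\le C\cH^{1/m}.
\end{equation}
By \eqref{orth}, the integrals of $n\ind_B-P$ against $1$, $y$ and $|y|^2$ are $O(\cH^{1/m})$. The three identities therefore become
\[
\dot N=\mathcal R,\qquad0=N\beta+\mathcal R,\qquad
\frac d{ds}\mt[P_N]=2(d-2)\cF[n\ind_B]+\frac{2\theta}d\mt[P]+\mathcal R .
\]

The left-hand side of the last identity is $O(|\dot N|)$. In $B$, the first variation of $\cF$ at $P$ is $W_+-\Gamma*P=W_-+|y|^2/(2d)+\text{const}$. Expanding around $P$, we obtain $\cF[n\ind_B]=\cF[P]+O(\cH^{1/m})$. Now \eqref{virial} gives $\theta-1=\mathcal R+O(\gamma_+^{q+1})$. Since $\cH=o(1)$, this proves \eqref{mod}.

\step2{The drift}
We decompose $b=\nabla U+\nabla\phi+b_0+b_1$, where
\[
b_0=\frac yd\Big(1-\frac{R^d}{|y|^d}\Big)_+,\qquad b_1=\nabla\Gamma*\big((1-\chi)n\big)+\frac{\theta-1}d\,y+\beta .
\]
The field $b_0$ vanishes in $B$, and $\dive b_0=\ind_{B^c}$. By \eqref{mod} and \eqref{tail},
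\begin{equation}\label{b1}
|b_1|\le C\big(\cH^{1/m}+\gamma_+^{q+1}\big)\qquad\text{on }B_{3K/4}.
\end{equation}
On the support of $\nabla\chi$ we have $b=b_0+o(1)$, so $b\cdot\nabla\chi\le0$. This gives $\dot N\le\omega\int_{B^c}n^m\le\omega\cD$.

\step3{The energy}
Taking into account that $B$ depends on $N$ and that $U=0$ on $\partial B$, the first variation of $\cL$ is $\zeta$. By (F2) and the weak formulation,
\[
\dot\cL=-\int n|\nabla\zeta|^2+\int n\nabla\zeta\cdot\big(b_0+\nabla(\phi-\Phi)+b_1\big).
\]
Here the pairing of $\nabla n^m$ with an unbounded field is understood after integration by parts.

Let $\chi_0$ be a cutoff equal to $1$ on $B_{K/2}$ and supported in $B_{3K/4}$. We write the field in parentheses as $\chi_0b_1+b_2$. Then $b_2$ is continuous, vanishes in $B$ and is bounded on $B_{2K}$. Also, $\dive b_2=1+o(1)$ uniformly on $B^c$. Hence
\[
\int n\nabla\zeta\cdot b_2=-\int_{B^c}n^m\dive b_2-\int_{B^c}n\nabla\Phi\cdot b_2
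\le-\frac12\int_{B^c}n^m+C\cH^{1/m}\|\nabla\Phi\|_{L^{q+1}} .
\]
Since $q+1<\frac{2d}{d-2}$, we have $\|\nabla\Phi\|_{L^{q+1}}\le C\|f\|_{L^2}$. We treat the term $\chi_0b_1$ with Young's inequality and \eqref{b1}, and obtain
\[
\dot\cL\le-\frac12\cD+C\big(\cH^{2/m}+\cH^{1/m+1/2}+\gamma_+^{2q+2}\big).
\]
Both exponents of $\cH$ exceed $1$, and $2q+2>q+\frac32$. By Proposition~\ref{prop:diss}, the error is $o(1)\cD$.
\end{proof}

\subsection{Trapping and convergence}

To use (F3) from the initial time onward, we make the following assumption.

\begin{enumerate}
\item[(H)] The solution $\rho$ has mass at most $\Lambda$. It extends to $t\ge-1$ as a weak solution of \eqref{drift}, with $\rho,|b|\le\Lambda$ for $-1\le t\le0$.
\end{enumerate}

This holds, for some $\Lambda$, if $\rho$ is a bounded solution of \eqref{KS} on $[-1,0]$. It also holds if $\rho_0$ has a Lipschitz pressure $p_0$: for $t<0$, take $\rho_t=\rho_0$ and $b=\nabla p_0$.

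\begin{proposition}\label{prop:trap}
For every small $\delta>0$ there is $\delta_1>0$ with the following property. Assume {\rm(H)} and $\|\rho_0-P_{\mu_0}\|_{L^\infty}\le\delta_1$. Then $\lambda$ and $X$ can be chosen so that $n(s)$ is $\delta$-admissible for all $s\ge0$. Moreover, $\rho_0\in\cO$, we have $N(s)\to\mu$ and $\cH(s)\to0$, and
\[
|T-1|+|x_*|+|\mu-\mu_0|=o(1).
\]
\end{proposition}

\begin{proof}
\step1{Choice of the parameters}
The last two conditions in \eqref{orth} are $d+1$ equations, of class $C^1$ in $(t,\lambda,X)$. For $\rho=P_{\mu_0}$ and $(\lambda,X)$ near $(1,0)$, they read
\[
\frac{\mu_0X}\lambda=0,\qquad\frac{\mt[P_{\mu_0}]+\mu_0|X|^2}{\lambda^2}=\mt[P_{\mu_0}] .
\]
The solution $(1,0)$ is nondegenerate. The implicit function theorem therefore provides $(\lambda,X)(0)$, which tends to $(1,0)$ as $\delta_1\to0$. It also continues these parameters as long as $\|n-P_{\mu_0}\|_{L^\infty}\le\delta$. We work on the maximal interval where this bound holds. There $\theta\in[\frac12,2]$ by \eqref{mod}.

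\step2{A priori bound}
Let $J(s)=\int_0^s\cD$. By \eqref{lyap} and \eqref{omega},
\[
\cL(s)+\frac J4\le\cL(0),\qquad(1+|\gamma(\mu_0)|)\big(N(s)-N(0)\big)\le\frac J8 .
\]
With the constant $C$ of Proposition~\ref{prop:coercive}, define
\[
\tilde k(N)=k(N)-k(\mu_0)-C\gamma(N)_+^{q+1}+(1+|\gamma(\mu_0)|)(N-\mu_0)_+ .
\]
By \eqref{kprime}, this continuous function is positive for $N\ne\mu_0$ near $\mu_0$. Combining the preceding inequalities, we obtain
\[
C^{-1}\cH(s)+\tilde k(N(s))+\frac{J(s)}8\le\cL(0)-k(\mu_0)+C|N(0)-\mu_0| .
\]
The right-hand side tends to zero with $\delta_1$. Hence so does $\sup_s\|n(s)-P_{\mu_0}\|_{L^2}$.

Since $\lambda$ decreases and (H) holds, on $[t-\lambda(t)^d/2,t]$ the density is at most $C\lambda(t)^{-d}$ and the drift is at most $C\lambda(t)^{1-d}$. By (F3), the functions $n(s)$ are uniformly H\"older continuous. For small $\delta_1$, interpolation gives $\|n(s)-P_{\mu_0}\|_{L^\infty}\le\delta/2$.

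Admissibility therefore persists. By (F1), the solution exists as long as $\lambda$ stays positive. Since $\theta\in[\frac12,2]$, the scale $\lambda$ vanishes at a finite time $T$, and $s\to\infty$ as $t\to T$.

\step3{Convergence}
The function $J$ is bounded and $N-\omega J$ is nonincreasing, so $N$ has a limit $\mu$. Along a sequence of times, $\cD\to0$. Proposition~\ref{prop:diss} then gives $\gamma(\mu)\le0$, that is, $\mu\le M_2$. It also gives $\cH\to0$, and hence $\cE\to0$, along this sequence.

Both $\cL$ and $k(N)$ converge, so $\cE(s)\to0$ as $s\to\infty$. By Proposition~\ref{prop:coercive}, $\cH(s)\to0$. It follows that $n(s)\to P_\mu$ uniformly, $\theta\to1$ and $\beta\to0$. Integrating in time, we find
\[
\frac{\lambda^d}{T-t}\to1,\qquad X(t)\to x_*,\qquad\frac{X-x_*}\lambda\to0
\]
for some $x_*$. This proves \eqref{spherical}. The estimate on $T$ and $x_*$ follows by integrating $|\theta-1|+|\beta|=o(1)$.
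\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}~{\rm i)}]
Let $\rho_0\in\cO$ have limiting mass $\mu_0$. For $t_1<T$, set $\tau=T-t_1$ and consider the solution $\tau\rho(t_1+\tau t,x_*+\tau^{1/d}x)$. If $t_1$ is close enough to $T$, it satisfies the hypotheses of Proposition~\ref{prop:trap} with strict inequalities, and with $\Lambda$ independent of $t_1$. By (F4), so does the same rescaling of any solution whose datum is close enough to $\rho_0$. Thus $\cO$ is open. Continuity of $T$, $x_*$ and $\mu$ follows because $\delta$ is arbitrary.
\end{proof}

\subsection{The final state}

\begin{lemma}\label{lem:final}
Let $\rho$ be a solution with $\rho_t\le C/(T-t)$. Then $\rho_t$ converges narrowly to a measure $\rho_T$. For $x_*\in\R^d$, every locally uniform limit of $(T-t)\rho(t,x_*+(T-t)^{1/d}\,\cdot\,)$ along a sequence $t\to T$ has mass $\rho_T(\{x_*\})$. The second moments of these limits are uniformly bounded.
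\end{lemma}

\begin{proof}
Symmetrizing the interaction term gives
\[
\Big|\frac d{dt}\int\varphi\rho\Big|\le C\|D^2\varphi\|_{L^\infty}\Big(\int\rho^m+\|\rho\|_*^2\Big)\le C\|D^2\varphi\|_{L^\infty}(T-t)^{\frac2d-1}.
\]
This is integrable in time, which yields tightness and convergence. We integrate from $t$ to $T$ with a rescaled test function, and then pass to a limit $\bar n$. The result is
\[
\Big|\int\varphi\,\bar n-\rho_T(\{x_*\})\varphi(0)\Big|\le C\|D^2\varphi\|_{L^\infty}\qquad\text{for all }\varphi\in C_c^2(\R^d).
\]
Finally, take $\varphi=\chi(y/L)$ and $\varphi=|y|^2\chi(y/L)$, and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}~{\rm ii)}]
By Lemma~\ref{lem:final}, only boundedness away from $x_*$ remains. Let $\tau=T-t$, and let $\psi$ be a smooth cutoff with compact support in $\R^d\setminus\{x_*\}$. Consider a spatial maximum point of $\psi^{2d}\rho$ where this function is at least $1$. The solution is classical there, and $\psi^{-1}\le\rho^{1/(2d)}$. Since $|\nabla u|\le C\tau^{-1+1/d}$, at this point we have
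\[
\partial_t\rho\le\rho\big(\rho+C\rho^{m-1}\psi^{-2}+C|\nabla u|\psi^{-1}\big)\le\rho\big(\rho+C\tau^{-1+\frac1{2d}}\big).
\]
By \eqref{spherical}, $\rho\le1/(2\tau)$ on the support of $\psi$ when $\tau$ is small. Gr\"onwall's lemma gives $\psi^{2d}\rho\le C\tau^{-1/2}$. This bound is integrable in time, so repeating the argument with a smaller cutoff proves boundedness.
\end{proof}

\section{Monotone initial data}\label{sec:radial}

\begin{lemma}[Intersection comparison]\label{lem:cross}
Let $\rho$ and $\tilde\rho$ be monotone solutions, with masses $M>\tilde M$ and existence times $T\le\infty$ and $\tilde T<\infty$. Set $Z(t,r)=\int_{B_r}(\rho_t-\tilde\rho_t)$.
\begin{enumerate}
\item[\rm i)] If $Z(t_0,\cdot)\ge0$ at some time $t_0$, then $T\le\tilde T$.
\item[\rm ii)] Suppose that $\tilde T<T$ and that there are no $r_1<r_2$ with $Z(0,r_1)>0>Z(0,r_2)$. Then $\rho(t,0)\le\tilde\rho(t,0)$ for $0<t<\tilde T$.
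\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t_1<\min\{T,\tilde T\}$, and choose $L$ so that $Z>0$ on $[0,t_1]\times[L,\infty)$. Where $\rho>0$, the function $\mathfrak m=\int_{B_r}\rho$ satisfies
\[
\partial_t\mathfrak m=\sigma_dr^{d-1}\partial_r\rho^m+\rho\,\mathfrak m .
\]
At a spatial local extremum of $Z$ with $t,r>0$, we have $\rho=\tilde\rho$. If this common value is zero, monotonicity gives $Z=M-\tilde M$ on $[r,\infty)$. If it is positive, then $\partial_tZ\ge\rho Z$ at a minimum and $\partial_tZ\le\rho Z$ at a maximum.

We apply this to $e^{-Ct}Z$ on $[0,t_1]\times[0,L]$, with $C>\sup\rho$. It follows that each component of $\{Z<0\}$ meets $\{t=0\}$, and each component of $\{Z>0\}$ meets $\{t=0\}\cup\{r=L\}$.

In particular, the inequality $Z\ge0$ is preserved in time. It implies $\rho(t,0)\ge\tilde\rho(t,0)$, which proves i).

For ii), suppose that $Z(t_1,r_1)>0>Z(t_1,r_2)$ with $r_1<r_2$. A path in $\{Z<0\}$ joins $(t_1,r_2)$ to a point $(0,r')$. A path in $\{Z>0\}$ joins $(t_1,r_1)$ either to $\{r=L\}$ or to a point $(0,r'')$, and the hypothesis forces $r''>r'$. In both cases the endpoints interlace on the boundary of the rectangle. The paths must then meet, which is impossible. Consequently, $\rho(t_1,0)>\tilde\rho(t_1,0)$ would imply $Z(t_1,\cdot)\ge0$, and i) would give $T\le\tilde T$.
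\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}~{\rm iii)}]
By (F5), the solution is monotone.

\step1{The blow-up rate}
We compare $\rho$ with the self-similar solution $\tilde\rho$ that has mass $\tilde M\in(M_c,\min\{M,M_2\})$ and blow-up time $\tilde T$. For large $\tilde T$ we have $Z(0,\cdot)\ge0$, so $T<\infty$.

Now take $\tilde M$ so close to $M_c$ that the support $B_{r_0}$ of $P_{\tilde M}$ satisfies $\tilde M>T|B_{r_0}|\,\|\rho_0\|_{L^\infty}$. For every $\tilde T<T$, the function $Z(0,\cdot)$ is nonpositive on the support of $\tilde\rho_0$ and nondecreasing outside it. So Lemma~\ref{lem:cross}~ii) applies. Letting $\tilde T\to T$ and recalling (F2), we obtain
\[
1\le(T-t)\rho(t,0)\le P_{\tilde M}(0).
\]

\step2{Identification of the limit}
Take $\lambda^d=T-t$ and $X=0$, so that $\theta=1$ and $\beta=0$. Given $s_j\to\infty$, a subsequence of $n(s_j+\cdot)$ converges locally uniformly to a bounded monotone solution $\bar n$ of the rescaled equation, defined for all $s\in\R$. By Lemma~\ref{lem:final}, its mass is $\mu=\rho_T(\{0\})$ and its second moment is bounded. Step 1 shows that $\mu>0$.

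The function $\cG=\cF[\bar n]-\mt[\bar n]/(2d)$ is therefore bounded. Writing $\bar p$ for the pressure of $\bar n$, we have
\[
\dot\cG=-\int\bar n\,\Big|\nabla\bar p-\nabla\Gamma*\bar n-\frac yd\Big|^2,\qquad\frac d{ds}\mt[\bar n]=\mt[\bar n]+2(d-2)\cG .
\]
Let $\cG_\pm$ be the limits of $\cG$ as $s\to\pm\infty$. Since the second moment is bounded,
\[
\mt[\bar n(s)]=-2(d-2)\int_0^\infty e^{-s'}\cG(s+s')\,ds' .
\]
It follows that $\cF[\bar n(s)]\to\frac2d\cG_\pm$ as $s\to\pm\infty$.

On the other hand, $\dot\cG\to0$ along some sequences $s\to\pm\infty$. Along subsequences, $\bar n(s)$ converges in $L^1\cap L^\infty$ to a monotone profile of mass $\mu$. By Theorem~\ref{thm:unique}, $\mu\in(M_c,M_2]$ and both limits equal $P_\mu$. Hence $\cG_+=\cG_-$, so $\dot\cG=0$ and $\bar n\equiv P_\mu$.

The limit does not depend on $(s_j)$. By monotonicity, $n(s)\to P_\mu$ uniformly on $\R^d$.
\end{proof}

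\section{The second critical mass}\label{sec:M2}

We now take $\mu_0=M_2$ in Proposition~\ref{prop:trap} and write $\ve=N-M_2$. Lemma~\ref{lem:gamma}, \eqref{kprime} and Proposition~\ref{prop:coercive} give
\begin{equation}\label{Y}
\begin{gathered}
\gamma=\gamma'(M_2)\ve+o(\ve),\qquad C^{-1}\cH-C|\ve|^{q+1}\le\cE\le C\cH+C|\ve|^{q+1},\\
Y:=\cL-k(M_2)\asymp\cH+\ve^2 .
\end{gathered}
\end{equation}
Since $\frac d{ds}\log\lambda^d=-\theta\to-1$, we also have $s\sim|\log(T-t)|$.

\subsection{The logarithmic regime}

\begin{proposition}\label{prop:slow}
For each $A\ge1$ there is $\ve_A>0$ with the following property. Suppose that $|\ve|\le\ve_A$ on $[s_0,\infty)$ and
\begin{equation}\label{cone}
\ve(s_0)>0,\qquad\cE(s_0)<A\,\ve(s_0)^2 .
\end{equation}
Then $\mu=M_2$. For large $s$ we have $\cH\le C\ve^{q+1}$ and $\ve\asymp s^{-\alpha}$. Moreover, the blow-up is logarithmic.
\end{proposition}

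\begin{proof}
\step1{The core mass stays above $M_2$}
By Propositions~\ref{prop:diss} and~\ref{prop:ode} and Young's inequality,
\begin{equation}\label{Edot}
\dot\cE=\dot\cL-k'(N)\dot N\le-\frac14\cD+C|\ve|\cH^{1/m}\le-C^{-1}\cE+C|\ve|^{q+1}.
\end{equation}
As long as $\ve>0$ and $\cE\le A\ve^2$, we have $\cH\le CA\ve^2$, and so $|\dot\ve|\le CA\ve^{2/m}$. Since $2/m>1$, $\ve$ cannot reach zero in finite time. Also, $|\dot\ve|/\ve$ is as small as we wish if $\ve_A$ is small.

By \eqref{Edot}, the ratio $\cE/\ve^2$ is decreasing when it is close to $A$. So both inequalities in \eqref{cone} persist. Thus $\mu\ge M_2$, and therefore $\mu=M_2$.

The same computation shows that $\cE/\ve^{q+1}$ stays bounded above. By \eqref{Y}, $\cH\le C\ve^{q+1}$ and $Y\asymp\ve^2$.

\step2{The upper bound}
Propositions~\ref{prop:diss} and~\ref{prop:ode} give $\dot Y\le-C^{-1}Y^{(q+3/2)/2}$. Since $\alpha=1/(q-\frac12)$, integration yields $\ve\le Cs^{-\alpha}$.

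\step3{The lower bound}
Let $s_2$ be large and put $\bar\ve=\ve(s_2)$. Choose $s_1<s_2$ with $\ve(s_1)=2\bar\ve$. Since $Y$ is nonincreasing,
\[
\sup_{[s_1,s_2]}(\cH+\ve^2)+\int_{s_1}^{s_2}\cD\le C\bar\ve^{\,2} .
\]

We measure the outgoing flux in a thin layer. Let $\ell=L\sqrt{\bar\ve}$, where $L\ge1$ will be fixed below. Let $\chi_\ell$ be a radial cutoff that passes from $1$ to $0$ in
\[
\Omega=\{R_{M_2}+\ell<|y|<R_{M_2}+2\ell\},
\]
with $\ell|\nabla\chi_\ell|+\ell^2|\Delta\chi_\ell|\le C$. For large $s_2$, the layer $\Omega$ lies outside $B$ throughout $[s_1,s_2]$. Hence $\int\chi_\ell n=N+O(\bar\ve^{\,2/m})$.

On $\Omega$ we have $|b_0|+|b_1|\le C\ell$. The number $q+1=\frac{2(d-1)}{d-2}$ is the trace exponent of $H^1$. On each sphere centered at the origin and contained in $\Omega$, it follows that
\[
\|\nabla\phi\|_{L^{q+1}}\le C\|f\|_{L^2}\le C\bar\ve .
\]
Thus $\|b\|_{L^{q+1}(\Omega)}\le C\ell^{1+1/(q+1)}$, and
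\[
\Big|\frac d{ds}\int\chi_\ell n\Big|\le C\ell^{-2}\cD+C\ell^{1/(q+1)}\cD^{1/m}.
\]
Integrating over $[s_1,s_2]$ gives
\[
\frac{\bar\ve}2\le\frac{C\bar\ve}{L^2}+C(\ell s_2)^{1/(q+1)}\,\bar\ve^{\,2/m}.
\]
We fix $L$ so that the first term on the right is at most $\bar\ve/4$. Then $\ell s_2\ge C^{-1}\bar\ve^{\,1-q}$, which means $\bar\ve\ge C^{-1}s_2^{-\alpha}$.

\step4{Return to the original variables}
The mass of $n$ in a set that contains $B$ and lies in a fixed ball is
\[
N+O(\cH^{1/m})=M_2+\ve+O(\ve^q).
\]
This proves the first formula of Theorem~\ref{thm:M2}~i).

For the second formula, fix $t_1$ close to $T$, and let $\ve_1$ be the value of $\ve$ at that time. Set $\varphi=\chi((x-X(t_1))/\lambda(t_1))$, and rescale so that $\lambda(t_1)=1$. For $t\ge t_1$, the core $X(t)+\lambda(t)B$ stays at a fixed distance from the support of $\nabla\varphi$.

Let $E(t)$ be the integral of $\rho^m$ outside the core. Then $E\le C\lambda^{2-d}\ve_1^2$. In $\frac d{dt}\int\varphi\rho$, diffusion and the symmetrized self-attraction of the exterior mass contribute $O(E)$. The attraction by the core contributes $O(E^{1/m})$. Both are integrable in time, since $\lambda^d\asymp T-t$. We obtain
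\[
\int\varphi\,d\rho_T=M_2+\ve_1+O(\ve_1^{2/m}).
\]
In the original variables, $\varphi$ lies between the indicator functions of the balls centered at $x_*$ with radii $K\lambda(t_1)/2$ and $3K\lambda(t_1)$. Since $\ve_1\asymp|\log\lambda(t_1)|^{-\alpha}$, the formula follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:M2}}

\begin{proof}[Proof of {\rm i)}]
As in the proof of Theorem~\ref{thm:stable}~i), we restart at a late time and apply Proposition~\ref{prop:trap}. We take $\delta$ so small that the bound on $|\ve|$ in Proposition~\ref{prop:slow} holds for $A=1$. If \eqref{cone} holds with $A=1$ at some time, the blow-up is logarithmic.

Suppose that it never holds. When $\ve>0$, we have $\ve^2\le\cE$, and \eqref{Y} gives $\ve^2\le C\cH$. When $\ve\le0$, we integrate \eqref{lyap} up to infinity and use $\mu=M_2$:
\[
|\ve(s)|\le\omega\int_s^\infty\cD\le4\omega Y(s)\le C(\cH+\ve^2).
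\]
This gives $|\ve|\le C\cH$. In both cases $Y\le C\cH\le C\cD$, so $Y$ decays exponentially in $s$. The same holds for $\theta-1$ and $\beta$ by \eqref{mod}, and for $\|n-P_{M_2}\|_{L^\infty}$ by interpolation with the H\"older bound. This is the first alternative.
\end{proof}

\begin{proof}[Proof of {\rm ii)}]
The two alternatives exclude each other. Hence, for a logarithmic solution, the previous proof shows that Proposition~\ref{prop:slow} applies. For all large $s$ we then have $\ve>0$ and $\cE\le C\ve^{q+1}<\ve^2$. We restart from $n(s)$ at such a time. The initial values of $\lambda$, $X$, $N$ and $\cE$ in Proposition~\ref{prop:trap} depend continuously on the density in $\cX$. By (F4), the strict inequalities \eqref{cone} therefore hold for all nearby data, and Proposition~\ref{prop:slow} applies to them.
\end{proof}

\begin{proof}[Proof of {\rm iii)}]
We center the ball at the origin.

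\step1{The uniform ball has the smallest central density}
Let $\tilde\rho$ be any monotone solution with mass $\tilde M<M$ and the same blow-up time $T$ as $\rho$. We claim that
\begin{equation}\label{lowest}
\rho(t,0)\le\tilde\rho(t,0)\qquad\text{for }0<t<T.
\end{equation}
On the support of $\rho_0$, the function $Z(0,r)$ of Lemma~\ref{lem:cross} is convex in the variable $|B_r|$ and vanishes at $0$. Outside this support it is positive. So the sign condition of Lemma~\ref{lem:cross}~ii) holds, both for $\tilde\rho$ and for all its rescalings. We apply the lemma to rescalings whose blow-up times increase to $T$, and obtain \eqref{lowest}.

Taking $\tilde\rho$ self-similar gives $P_\mu(0)\le P_{\tilde M}(0)$ for every $\tilde M\in(M_c,\min\{M,M_2\})$. By Theorem~\ref{thm:unique}, $\mu\ge\tilde M$. Since also $\mu\le\min\{M,M_2\}$, we conclude that $\mu=\min\{M,M_2\}$.

\step2{A monotone logarithmic solution}
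Assume $M>M_2$. Take $\tilde\rho_0=(1+\eta)P_{M_2}$, with $\eta>0$ small enough that its mass is below $M$. Its pressure is Lipschitz, so Proposition~\ref{prop:trap} applies for small $\eta$. By symmetry, $X\equiv0$.

At $s=0$ we have $\ve=\eta M_2$ and $\lambda=1+O(\eta)$. The pressures of $n$ and $P_N$ differ by $O(\eta)$ uniformly, so $\cH=O(\eta^2)$. Thus \eqref{cone} holds with $A$ independent of $\eta$, and Proposition~\ref{prop:slow} applies when $\eta$ is small.

For this solution and large $s$, we have $\|n-P_N\|_{L^2}\le C\ve^{(q+1)/2}$, and the exponent is larger than $1$. Near the origin, all spatial derivatives of $n$ and $P_N$ are bounded, by (F3) and \eqref{ode}. Interpolation gives $n(s,0)=P_N(0)+o(\ve)$.

By \eqref{mod}, $\theta=1+O(\ve^q)$, so $\lambda^d/(T-t)=1+O(\ve^q)$. Finally, the proof of Theorem~\ref{thm:unique} shows that $\partial_\mu P_\mu(0)<0$ at $M_2$. After rescaling $\tilde\rho$ so that it blows up at time $T$, we conclude that
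\[
(T-t)\tilde\rho(t,0)\le P_{M_2}(0)-C^{-1}|\log(T-t)|^{-\alpha}\qquad\text{for $t$ near $T$.}
\]

\step3{Conclusion}
By \eqref{lowest}, the same upper bound holds for $\rho$. It excludes the first alternative in i), so the blow-up of $\rho$ is logarithmic. The assertion about nearby data follows from ii).
\end{proof}

\end{document}
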